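\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\E{{\mathcal E}}
\def\HH{{\mathcal H}}
\def\OO{{\mathcal O}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\Cl{\operatorname{Cl}}
\def\Pic{\operatorname{Pic}}
\def\Proj{\operatorname{Proj}}
\def\Res{\operatorname{Res}}
\def\rel{{\operatorname{rel}}}

\begin{document}
\title[Kulikov models of symplectic degenerations]{On the existence of Kulikov models for degenerations of holomorphic symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We extend the theorem of Kulikov, Persson and Pinkham on degenerations of K3 surfaces to all hyperk\"ahler manifolds, and more generally to all projective holomorphic symplectic manifolds. Every projective semistable degeneration has a model that is semistable as an orbifold and on which the symplectic form stays nondegenerate. The orbifold points are abelian and have codimension at least four. We also show that for general symplectic manifolds they cannot be avoided.
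\end{abstract}

\maketitle

\section{Main definitions and results}

A degeneration of K3 surfaces can be brought to a normal form by a base change and a birational modification of the central fiber. The total space becomes smooth, the central fiber becomes a reduced divisor with normal crossings, and the holomorphic 2-form extends without degenerating. This theorem of Kulikov \cite{Ku} and Persson--Pinkham \cite{PP} is a basic tool in the study of compactified moduli spaces of K3 surfaces.

Hyperk\"ahler manifolds share much of their theory with K3 surfaces, but a normal form for their degenerations has been known only in special cases. Below we obtain one in general. We begin with the terminology; for singularities of pairs see \cite{KM,Ko}.

By a {\em symplectic manifold\/} we mean a connected complex projective manifold of dimension $2n$ that carries a nondegenerate holomorphic 2-form. It is {\em hyperk\"ahler\/} if it is simply connected and its holomorphic 2-forms are all proportional. Let $C$ be a smooth complex algebraic curve, $0\in C$ a point, $t$ a local parameter at $0$, and $C^*=C\setminus\{0\}$. We shrink $C$ around $0$ whenever convenient. A {\em degeneration\/} is a flat projective morphism $f\colon\X\to C$ whose fibers $X_t$ over $C^*$ are symplectic manifolds. It is {\em semistable\/} if $\X$ is smooth and $X_0$ is a reduced divisor with simple normal crossings. Every degeneration becomes semistable after a finite base change and a modification of the central fiber \cite{KKMS}.

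A {\em model\/} of $\X$ is a normal algebraic space $\Y$, proper and flat over $C$, that is identified with $\X$ over $C^*$. Denote by $\Sigma$ the closed subset of the central fiber $Y_0$ where $\Y$ is singular or $Y_0$ is not a reduced divisor with simple normal crossings. Outside $\Sigma$ we have the vector bundles of relative logarithmic forms
\[
\Omega^p_{\Y/C}(\log)=\Omega^p_\Y(\log Y_0)\Big/\frac{dt}{t}\wedge\Omega^{p-1}_\Y(\log Y_0).
\]
An algebraic relative 2-form $\sigma$ defined over $C^*$ is {\em compatible\/} with $\Y$ if it extends to a nondegenerate section of $\Omega^2_{\Y/C}(\log)$ on $\Y\setminus\Sigma$. A {\em Kulikov model\/} is a model with $\Sigma=\varnothing$ that has a compatible form.

A {\em Kulikov chart\/} for $(\Y,\sigma)$ at $y\in Y_0$ is an isomorphism of the analytic germ $(\Y,y)$ with a quotient $V/G$, where $V=(\C^{2n+1},0)$ and

(a) $t=x_1\cdots x_r$ for some of the coordinates $x_1,\dots,x_r$ on $V$;

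(b) $G$ is a finite group of diagonal matrices that acts faithfully on $x_1,\dots,x_r$ and acts freely outside a subset of codimension at least~4;

(c) $\sigma$ extends to a nondegenerate section of $\Omega^2_{V/C}(\log)$.

An {\em orbifold Kulikov model\/} is a model with a compatible form that has such a chart at every point of $Y_0$. It is thus the coarse space of a smooth Deligne--Mumford stack, semistable over $C$ and equipped with a relative logarithmic symplectic form.

\begin{problem}\label{prob}
Does every degeneration of symplectic, in particular of hyperk\"ahler, manifolds have a Kulikov model, or at least an orbifold Kulikov model, after a finite base change?
\end{problem}

Apart from the question of K\"ahlerness, Kulikov models are the good degenerations of Nagai \cite{Nag}. He constructed examples for Hilbert squares of K3 surfaces and regarded their existence in general as too much to expect. Harder \cite{Ha} studied their geometry assuming that they exist. Semistable stacks with a relative logarithmic symplectic form were constructed in \cite{GHHZ} for Hilbert schemes of points on type~II degenerations of K3 surfaces; for type~III see \cite{Ts,ST}. For arbitrary hyperk\"ahler manifolds with finite monodromy on $H^2$, Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} obtained a smooth central fiber after a base change and a birational modification.

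For infinite monodromy, the best general result known to us is the existence of a divisorial log terminal (dlt) minimal model \cite{Fu1,KLSV}. Here we call a model $\Y$ {\em minimal\/} if $K_\Y$ is trivial, $Y_0$ is reduced with $\Q$-Cartier components, and $(\Y,Y_0)$ is dlt. The last condition means that the pair is log canonical and $\Sigma$ contains none of its log canonical centers. It guarantees normal crossings only at the generic points of the strata of $Y_0$.

Let $D_1,\dots,D_r$ be the components of the central fiber of a minimal model that pass through a point $y$. Choose $m>0$ and local equations $g_i$ of the divisors $mD_i$ with $g_1\cdots g_r=t^m$, and put
\[
e_i=\frac1m\frac{dg_i}{g_i},\qquad\text{so that}\qquad e_1+\dots+e_r=\frac{dt}t.
\]
Let $F_y\subset X_t$ be the Milnor fiber of the function $t$ at $y$. We call a class in $H^2(F_y,\C)$ {\em toric\/} if it is a linear combination of the classes of the forms $e_i\wedge e_j$.

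We prove three results. The second is the main one, and the first is its local ingredient.

\begin{theorem}\label{thm:local}
Let $\Y$ be a minimal model of a semistable degeneration, and let $\sigma$ be a form compatible with $\Y$. Then $(\Y,\sigma)$ has a Kulikov chart at $y\in Y_0$ if and only if every class in $H^2(X_t,\Q)$ restricts to a toric class on $F_y$.
\end{theorem}

\begin{theorem}\label{thm:main}
Every semistable degeneration of symplectic manifolds has an orbifold Kulikov model, which can be chosen to be a small modification of a projective minimal model. Consequently, every degeneration of hyperk\"ahler manifolds has an orbifold Kulikov model after a finite base change.
\end{theorem}

\begin{theorem}\label{thm:sharp}
For every $n\ge2$ there is a degeneration of symplectic manifolds of dimension $2n$ that has no Kulikov model after any finite base change.
\end{theorem}

\begin{remark}
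For $n=1$ condition (b) forces $G$ to be trivial, so Theorem~\ref{thm:main} contains the projective case of the theorem of Kulikov, Persson and Pinkham. As in that theorem, the model is not asserted to be projective or K\"ahler. Theorems~\ref{thm:main} and~\ref{thm:sharp} answer both parts of Problem~\ref{prob} for symplectic manifolds, and the orbifold part for hyperk\"ahler manifolds. The manifolds in Theorem~\ref{thm:sharp} are not simply connected, and we do not decide whether orbifold points can always be removed in the hyperk\"ahler case.
\end{remark}

Our focus on a compatible 2-form comes from the paper of Gekhtman, Shapiro and Vainshtein \cite{GSV} on exchange graphs of cluster algebras. They recover the exchange relations from a compatible closed 2-form, and then remove coefficients by means of toric actions. In geometric terms, the residue of their form along $x_k=0$ is a multiple of the logarithmic differential of the monomial that governs the $k$th exchange relation. We recover the singularities of a minimal model from its 2-form in a loosely analogous way. The residue along a component $x_i=0$ turns out to be the logarithmic differential of a monomial, and the associated Hamiltonian vector field agrees along this component with the toric field $x_i\,\partial/\partial x_i$. Dividing these fields by $x_i$, we get a flow that carries a point of the central fiber into a smooth fiber.

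\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

In a Kulikov chart, $F_y$ is a finite quotient of a space that is homotopy equivalent to a torus and whose cohomology is generated by the $e_i$. This proves the necessity of the condition, and we turn to its sufficiency.

Let $W$ be a small neighborhood of $y$ and $W^*=W\setminus Y_0$. We shrink $W$ freely, so forms are germs at $y$ and cohomology groups are direct limits over neighborhoods of $y$. Cohomology is rational unless stated otherwise.

Let $V$ be the normalization of the germ $W$ in the field obtained by adjoining the roots $x_i=g_i^{1/m}$, chosen so that $t=x_1\cdots x_r$. We keep the name $y$ for the unique point of $V$ over $y$. Then $e_i=dx_i/x_i$ and $W=V/G$, where the Galois group $G$ acts faithfully on $x_1,\dots,x_r$ by roots of unity. Near a smooth point of $W$ every $g_i$ is an $m$th power, so $V\to W$ is \'etale over the smooth locus. For $I\subset[1,r]$ put
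\[
P_I=\{x_i=0\text{ for all }i\in I\}\subset V,\qquad D_I=P_I/G\subset W,
\]
and let $V_0=\{t=0\}\subset V$. For a subset $Z$ of $V$ or $W$, let $Z^\circ$ be its part over the complement of $\Sigma$.

The pair $(V,V_0)$ is again dlt by \cite[5.20]{KM}, and the components $P_i$ are Cartier. Repeated adjunction \cite[5.22, 5.51, 5.59]{KM}, \cite[4.16]{Ko} gives the following standard facts. Each $P_I$, including $P_\varnothing=V$, is a normal germ of codimension $|I|$ with rational singularities, and $P_I^\circ$ is nonempty, hence connected. The same then holds for the quotients $D_I$.

Moreover, $\Sigma$ has codimension at least 2 in $Y_0$. Indeed, a point of codimension 1 of $D_i$ is either the generic point of some $D_{ij}$, or a smooth point of the Cartier divisor $Y_0$, and hence of $\Y$.

For a normal germ $Z$, denote by $\Cl(Z)$ the group of classes of reflexive sheaves of rank one on the analytic germ, tensored with $\Q$. The next statement is essentially known, cf.~\cite{Fl}.

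\begin{lemma}\label{lem:rat}
Let $Z$ be a germ of an algebraic variety with rational singularities, and let $Z'\subset Z$ be a smooth Zariski open subset whose complement has codimension $c\ge2$. Then $H^1(Z')=0$. If $c\ge3$, then $c_1\colon\Cl(Z)\to H^2(Z')$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\pi\colon\widetilde Z\to Z$ be a resolution that is an isomorphism over the smooth locus. Since $\pi_*\OO=\OO$ and $R^q\pi_*\OO=0$ for $q>0$, the exponential sequence gives $H^1(\widetilde Z)=0$ and $H^2(\widetilde Z)=\Pic(\widetilde Z)\otimes\Q$. For $q<c$ the restriction map from intersection cohomology, $IH^q(Z)\to H^q(Z')$, is bijective. By the decomposition theorem \cite{BBD} it factors through $H^q(\widetilde Z)$. Hence $H^q(\widetilde Z)\to H^q(Z')$ is onto for $q<c$. For $q=2$ the kernel of this map is spanned by the exceptional divisors, and so is the kernel of the surjection $\Pic(\widetilde Z)\otimes\Q\to\Cl(W')$ with $W'=Z$.
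\end{proof}

Let $E$ be the rational vector space with basis $e_i/2\pi\sqrt{-1}$, $i\in[1,r]$, and let $\tau$ be the sum of the basis vectors. For a suitable choice of $W$, the function $t$ makes $W^*$ a fiber bundle over a punctured disc, with fiber $F=F_y$ of finite homotopy type \cite{Le}. Denote its monodromy by $T$.

\begin{lemma}\label{lem:top}
{\rm(i)} The map $\bigwedge^\bullet E\to H^\bullet(W^*)$ is injective, $H^1(W^*)=E$, and $H^2(W^*)=\Cl(W)\oplus\bigwedge^2E$, where the first summand is embedded by $c_1$.

{\rm(ii)} No nonzero element of $\Cl(W)$ restricts to a toric class on $F$.

{\rm(iii)} If $a\in H^2(F)$ and $(T-1)a$ is toric, then $a$ is the sum of a toric class and the restriction of an element of $\Cl(W)$.
\end{lemma}

\begin{proof}
The Leray spectral sequence of the inclusion $W^*\subset W^\circ$ has
\[
E_2^{p,q}=\bigoplus_{|I|=q}H^p(D_I^\circ).
\]
The $q$-fold products of distinct basis vectors of $E$ map to a basis of $E_2^{0,q}$. They are therefore independent in $H^q(W^*)$, and all differentials starting at $E^{0,q}$ vanish. By Lemma~\ref{lem:rat}, $E_2^{1,0}=E_2^{1,1}=0$ and $E_2^{2,0}=\Cl(W)$. This gives (i).

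Consider now the Wang sequence
\[
H^{q-1}(F)\xrightarrow{T-1}H^{q-1}(F)\xrightarrow{\ \delta\ }H^q(W^*)\to H^q(F)\xrightarrow{T-1}H^q(F),
\]
in which $\delta(b|_F)=\pm\tau\cup b$. The kernel and the cokernel of $T-1$ have equal dimensions. These equal $1$ on $H^0(F)$, since $W^*$ is connected, and hence $r-1$ on $H^1(F)$, since $\dim H^1(W^*)=r$. So the kernel of $H^2(W^*)\to H^2(F)$ has dimension $r-1$. It contains $\tau\wedge E$ and therefore coincides with it. Together with (i), this proves (ii).

Finally, let $(T-1)a=b|_F$ with $b\in\bigwedge^2E$. Then $\tau\cup b=0$, so $b\in\tau\wedge E$ by (i), and $b|_F=0$. Thus $a$ is invariant and comes from $H^2(W^*)$, and (iii) follows from (i).
\end{proof}

The hypothesis of the theorem is used only in the following lemma. It produces a form on the total space that is closed up to a term divisible by~$t$.

\begin{lemma}\label{lem:lift}
Assume that every class in $H^2(X_t)$ restricts to a toric class on $F$. Then there is a meromorphic 2-form $\omega$ on $W$, with poles in $Y_0$, that restricts to $\sigma$ on the fibers and satisfies
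\begin{equation}\label{eq:closed}
d\omega\in t\cdot\Omega^3(\log Y_0)\quad\text{on }W^\circ.
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be the field of germs of meromorphic functions of $t$. Let $A^\bullet$ be the complex of germs at $y$ of meromorphic forms with poles in $Y_0$, and put $B^\bullet=A^\bullet/\frac{dt}t\wedge A^{\bullet-1}$. Since $dt$ does not vanish on $W^*$, multiplication by $dt/t$ embeds $B^{\bullet-1}$ into $A^\bullet$. We get an exact sequence
\begin{equation}\label{eq:GM}
H^2(A)\to H^2(B)\xrightarrow{\ \nabla\ }H^2(B)\xrightarrow{\frac{dt}t\wedge}H^3(A),
\end{equation}
where $\nabla$ is the Gauss--Manin derivative along $t\,d/dt$. By Grothendieck's comparison theorem \cite[Theorem~2]{Gr}, which requires smoothness only outside the polar divisor, $H^q(A)=H^q(W^*,\C)$. Let $M\subset H^2(B)$ be the $K$-span of the forms $e_i\wedge e_j$.

Let $\HH$ be the second relative algebraic de Rham cohomology of $\X$ over $C^*$, with scalars extended to $K$. On an affine \'etale neighborhood of $y$ with the central fiber removed, de Rham classes are represented by algebraic forms. Restriction thus defines a $K$-linear map $\HH\to H^2(B)$ that commutes with $\nabla$. Since $\X$ is semistable, the connection on $\HH$ is regular and has unipotent monodromy \cite{St}. So $\HH$ has a basis in which $\nabla$ sends each vector to a combination of the preceding ones. Let us show by induction that the images of these vectors lie in $M$.

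Let $\mu$ be such an image. By the inductive assumption, $\nabla\mu=\sum c_{ij}(t)\,e_i\wedge e_j$. Subtracting an element of $M$ from $\mu$, we can make all the $c_{ij}$ constant. By~\eqref{eq:GM}, the form $\frac{dt}t\wedge\sum c_{ij}e_i\wedge e_j$ is exact. By Lemma~\ref{lem:top}(i), it vanishes in $\bigwedge^3E\otimes\C$. Hence $\sum c_{ij}e_i\wedge e_j$ is divisible by $dt/t$, that is, $\nabla\mu=0$. Therefore $\mu$ comes from a class $a+b\in H^2(A)$ with $a\in\Cl(W)\otimes\C$ and $b\in\bigwedge^2E\otimes\C$. The restriction of $\mu$ to $F$ differs by a toric class from the restriction of a class in $H^2(X_t,\C)$, so it is toric. Lemma~\ref{lem:top}(ii) gives $a=0$, and hence $\mu\in M$.

In particular, the class of $\sigma$ lies in $M$. Eliminating $e_r$, we see that $\sigma$ is the restriction to the fibers of a form
\[
\omega=\sum_{i<j<r}\lambda_{ij}(t)\,e_i\wedge e_j+d\eta,\qquad \lambda_{ij}\in K,\quad \eta\in A^1.
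\]
Near a general point of $D_{\{i,j,r\}}$ choose coordinates $u_i,u_j,u_r,\dots$ in which $D_l=\{u_l=0\}$ for $l=i,j,r$ and $t=u_iu_ju_r$. Consider the torus in $X_t$ on which $|u_i|=|u_j|=\varepsilon$ and all coordinates other than $u_i,u_j,u_r$ vanish. The integral of $\sigma$ over it equals $(2\pi\sqrt{-1})^2\lambda_{ij}(t)$. Since $\sigma$ is a holomorphic section of $\Omega^2_{\Y/C}(\log)$ near this point, $\lambda_{ij}$ is holomorphic at $t=0$. Consequently,
\[
d\omega=t\,\frac{dt}t\wedge\sum_{i<j<r}\lambda_{ij}'(t)\,e_i\wedge e_j
\]
satisfies~\eqref{eq:closed}.
\end{proof}

From now on we work on $V^\circ$, and we pull $\sigma$ and $\omega$ back to it. Write $\Omega^p=\Omega^p_V(\log V_0)$ and $\Omega^p_\rel=\Omega^p_{V/C}(\log)$. The restrictions of these bundles to $V_0$ and to the strata $P_I$ again form complexes. Denote by $\Omega^p_{P_I}(\log)$ the bundle of forms on $P_I^\circ$ with logarithmic poles along the smaller strata. Elimination of $e_i$ gives
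\begin{equation}\label{eq:restr}
\Omega^\bullet_\rel|_{P_i}=\Omega^\bullet_{P_i}(\log),\qquad
\Omega^1_\rel|_{P_{ij}}=\OO\cdot e_j\oplus\Omega^1_{P_{ij}}(\log).
\end{equation}
Call a 1-form {\em monomial\/} if it equals $\sum c_le_l+dh$ with $c_l\in\C$ and $h\in\OO_{V,y}$. Such a form is the logarithmic differential of $\exp(h)\prod x_l^{c_l}$.

\begin{lemma}\label{lem:mon}
{\rm(i)} Every closed section of $\Omega^1_{P_i}(\log)$ over $P_i^\circ$ is the restriction of a monomial form with $c_i=0$.

{\rm(ii)} Every closed section of $\Omega^1_\rel|_{V_0}$ over $V_0^\circ$ is the restriction of a monomial form.
\end{lemma}

\begin{proof}
(i) The residue of a closed form along the connected divisor $P_{il}^\circ$ is a constant $c_l$. After subtracting $\sum_{l\ne i}c_le_l$ we get a closed holomorphic form on $P_i^\circ$. It is exact by Lemma~\ref{lem:rat}. Its primitive extends to $P_i$ by normality, and then to $V$.

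(ii) By (i) and~\eqref{eq:restr}, the given section restricts to $\sum_lc^i_le_l+dh_i$ on $P_i$, where $h_i\in\OO_{P_i,y}$ and $h_i(y)=0$. Fix $i\ne j$ and put $c_l=c^i_l-c^j_l$. Comparing the two expressions on $P_{ij}$ by means of~\eqref{eq:restr}, we find
\[
c_j=c_i,\qquad \sum_{l\ne i,j}(c_l-c_i)e_l+d(h_i-h_j)=0\quad\text{on }P_{ij}^\circ.
\]
Taking residues along $P_{\{i,j,l\}}$ gives $c_l=c_i$ for all $l$, and then $h_i=h_j$ on $P_{ij}$. Since $\sum e_l=0$ in $\Omega^1_\rel$, the forms $\sum_lc^i_le_l$ all coincide there.

It remains to glue the $h_i$. Suppose that $h\in\OO_{V,y}$ restricts to $h_j$ on $P_j$ for all $j<i$. Then $h_i-h|_{P_i}$ vanishes on each $P_{ij}$ with $j<i$, so it is divisible by $x_1\cdots x_{i-1}$ on the normal germ $P_i$. Adding a suitable multiple of this product to $h$, we achieve $h|_{P_i}=h_i$ as well.
\end{proof}

Let us now reduce the poles of $\omega$ to logarithmic ones. Suppose that $t^k\omega$ is a section of $\Omega^2$, where $k\ge1$; this holds for large $k$. Its image $t^k\sigma$ in $\Omega^2_\rel$ vanishes on $V_0$. Hence
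\[
(t^k\omega)|_{V_0}=\frac{dt}t\wedge\beta
\]
for a unique section $\beta$ of $\Omega^1_\rel|_{V_0}$. By this formula and~\eqref{eq:closed}, the form
\[
d(t^k\omega)=k\,\frac{dt}t\wedge t^k\omega+t^kd\omega
\]
vanishes on $V_0$ as a section of $\Omega^3$, which means that $\beta$ is closed. By Lemma~\ref{lem:mon}(ii), $\beta$ is the restriction of a monomial form $\theta$. Replace $\omega$ by
\[
\omega-t^{-k}\,\frac{dt}t\wedge\theta.
\]
This changes neither $d\omega$ nor the restriction of $\omega$ to the fibers, and it lowers $k$ by one. After finitely many steps, $\omega$ becomes a section of $\Omega^2$ that lifts $\sigma$ and satisfies~\eqref{eq:closed}.

We can now read off the structure of $V$ from the residues of $\omega$. Let $\Theta$ be the bundle of logarithmic vector fields on $V^\circ$, dual to $\Omega^1$. Since $\sigma$ is nondegenerate, the map
\begin{equation}\label{eq:ham}
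\Theta\to\Omega^1_\rel\oplus\OO,\qquad v\mapsto\Bigl(\iota_v\omega\bmod\frac{dt}t,\ \frac{v(t)}t\Bigr),
\end{equation}
is injective on fibers. The ranks are equal, so it is an isomorphism of vector bundles.

By~\eqref{eq:closed}, the residue $\Res_{P_i}\omega$ is closed. By Lemma~\ref{lem:mon}(i), it is the restriction of a monomial form $\theta_i$ that has no pole along $P_i$. Let $v_i$ be the section of $\Theta$ that is sent to $(\theta_i,1)$ by~\eqref{eq:ham}. Near a point of $P_i^\circ$, complete those $x_l$ that vanish there to a coordinate system. The field $x_i\,\partial/\partial x_i$ is sent by~\eqref{eq:ham} to a section whose restriction to $P_i$ is $(\Res_{P_i}\omega,1)$. Thus it agrees with $v_i$ along $P_i$ as a section of $\Theta$, that is,
\[
v_i=x_i\frac{\partial}{\partial x_i}+x_iw
\]
for a logarithmic field $w$. It follows that $\xi_i=v_i/x_i$ is a holomorphic vector field on $V^\circ$, and that
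\[
\xi_i(x_i)\equiv1\pmod{x_i},\qquad \xi_i(x_j)\equiv0\pmod{x_j}\quad\text{for }j\ne i.
\]
By normality, $\xi_i$ extends to a derivation of $\OO_{V,y}$, and the congruences remain valid. In particular, $\xi_i(x_j)(y)=\delta_{ij}$.

Embed $V$ in an affine space and lift $\xi_1+\dots+\xi_r$ to an ambient vector field. It preserves the ideal of $V$, so its flow $\phi_s$ consists of local automorphisms of $V$. We have $x_j(\phi_s(y))=s+O(s^2)$ for every $j$. Hence $\phi_s(y)\notin V_0$ for small $s\ne0$. But $V\setminus V_0$ is smooth, being \'etale over $W^*$. Therefore $V$ is smooth at $y$.

The differentials $dx_1,\dots,dx_r$ are independent at $y$, so we can complete $x_1,\dots,x_r$ to a coordinate system by eigenfunctions $z_1,\dots,z_{2n+1-r}$ of $G$. This gives (a). The complement of $V^\circ$ has codimension at least 2, so both $\sigma$ and its nondegeneracy extend to $V$, which gives (c).

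To check (b), take $g\ne1$ in $G$. Since $g$ fixes $t=x_1\cdots x_r$, it moves at least two of the $x_i$. It has no fixed points in $V^\circ$, while $P_{[1,r]}^\circ$ is nonempty, so it moves some $z_l$. The form $\sigma^n\wedge dt/t$ is $G$-invariant and equals a unit times $e_1\wedge\dots\wedge e_r\wedge dz_1\wedge\dots\wedge dz_{2n+1-r}$. So the eigenvalues of $g$ on the $z_l$ have product 1, and $g$ moves at least two of them. Thus the fixed locus of $g$ has codimension at least~4. \qed

\begin{remark}
For $r=1$, Theorem~\ref{thm:local} is close to Namikawa's results on local triviality of deformations of $\Q$-factorial terminal symplectic varieties \cite{Na1,Na2}, which we have not used. Hamiltonian flows were applied to symplectic singularities by Kaledin \cite{Ka}. For residues of logarithmic symplectic forms on smooth varieties see \cite{MPS}.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}

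Let $f\colon\X\to C$ be semistable. We first choose the 2-form.

\begin{lemma}\label{lem:form}
There is a section $\sigma$ of $\Omega^2_{\X/C}(\log)$ such that $\sigma^n\wedge dt$ generates $f_*\OO(K_\X)$ at $0$.
\end{lemma}

\begin{proof}
Let $N=\log T$, where $T$ is the unipotent monodromy on $H^\bullet(X_t)$. Let $F(z)$ be the Hodge filtration of $X_t$ for $t=\exp(2\pi\sqrt{-1}z)$, and let $F_\infty=\lim\exp(-zN)F(z)$ be the limit Hodge filtration. By \cite{St}, the sheaf $f_*\Omega^p_{\X/C}(\log)$ is a subbundle of the canonical extension of $R^pf_*\C$, and its fiber at $0$ is $F^p_\infty H^p$. The operators $\exp(-zN)$ are ring automorphisms, so the wedge product on these fibers is the cup product. Multiplication by $dt$ identifies $\Omega^{2n}_{\X/C}(\log)$ with $\OO(K_\X)$. It therefore suffices to find $a\in F_\infty^2H^2$ with $a^n\ne0$.

Let $\Gamma$ be the Mumford--Tate group of $H^\bullet(X_t)$ for very general $t$. It is reductive and acts by graded ring automorphisms. It contains a power of $T$ by \cite[Proposition~7.5]{De}, so $\Gamma(\C)$ contains all $\exp(zN)$. The filtrations $F(z)$ come from a continuous family of cocharacters of $\Gamma$, and hence lie in a single orbit of $\Gamma(\C)$. This orbit is projective, since the stabilizer of $F(z)$ is parabolic. Thus $F_\infty=gF(z)$ for some $g\in\Gamma(\C)$, and we can take for $a$ the image under $g$ of the class of a symplectic form on $X_t$.
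\end{proof}

By Fujino's theorem \cite[Theorem~1.1]{Fu1}, a sequence of flips and divisorial contractions over $C$ takes $\X$ to a projective model $\Y^0$ with $\Q$-factorial terminal singularities, trivial canonical class and dlt central fiber. The steps do not affect the fibers over $C^*$, on which $K_\X$ is trivial. So $\Y^0$ is a minimal model in our sense.

Every prime divisor of $\Y^0$ comes from $\X$, so the form $\sigma$ of Lemma~\ref{lem:form} is a section of $\Omega^2_{\Y^0/C}(\log)$ outside $\Sigma$. The spaces $\X$ and $\Y^0$ have the same global canonical forms. Since $K_{\Y^0}$ is trivial, the generator $\sigma^n\wedge dt$ vanishes nowhere on $\Y^0$. Hence $\sigma$ is compatible with $\Y^0$.

It remains to modify $\Y^0$ so that the condition of Theorem~\ref{thm:local} holds at every point. Say that $\gamma\in H^2(X_t)$ is {\em toric on\/} a minimal model $\Y$ if its restriction to $F_y$ is toric for every $y\in Y_0$.

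\begin{lemma}\label{lem:small}
Let $\Y$ be a minimal model with a compatible form $\sigma$, and let $\gamma\in H^2(X_t)$ be such that $(T-1)\gamma$ is toric on $\Y$. Then there is a small proper birational morphism $\pi\colon\Y'\to\Y$ with the following properties: $\Y'$ is a minimal model, $\sigma$ is compatible with $\Y'$, and both $\gamma$ and all classes toric on $\Y$ are toric on $\Y'$.
\end{lemma}

\begin{proof}
Consider the sheaf $\Psi$ of second cohomology of nearby cycles on $Y_0$; its stalks are $H^2(F_y)$. By Lemma~\ref{lem:top}(i), the rational toric classes are spanned by the restrictions of products of two classes in $H^1(W^*)$. They thus form a subsheaf $\Psi'\subset\Psi$. Let $\mathcal C$ be the sheaf of local class groups, with stalks $\Cl(\Y,y)$; it is supported on $\Sigma$. By Lemma~\ref{lem:top}(ii), the first Chern class embeds $\mathcal C$ into $\Psi/\Psi'$. The class $\gamma$ defines a global section of $\Psi/\Psi'$, and by Lemma~\ref{lem:top}(iii) all its germs lie in $\mathcal C$. So $\gamma$ defines a global section $s$ of $\mathcal C$.

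Cover $\Y$ by analytic open sets $W_\alpha$ on which a positive multiple of $s$ is represented by a reflexive sheaf $L_\alpha$ of rank one. The space $\Y$ has Kawamata log terminal singularities. On a complex space with such singularities, the algebra $\bigoplus_{k\ge0}L^{[k]}$ of reflexive powers of any reflexive sheaf $L$ of rank one is locally finitely generated \cite{Fu2}. Hence
\[
W_\alpha'=\Proj\bigoplus_{k\ge0}L_\alpha^{[k]}\to W_\alpha
\]
is a small proper modification by a normal space, it is an isomorphism outside $\Sigma$, and the transform of $L_\alpha$ on $W'_\alpha$ is $\Q$-Cartier, see \cite[6.2]{KM}.

Near each point of $W_\alpha\cap W_\beta$, suitable positive reflexive powers of $L_\alpha$ and $L_\beta$ are isomorphic. So $W'_\alpha$ and $W'_\beta$ are locally isomorphic over this intersection. The isomorphisms are the identity over a dense open set and are therefore unique. Consequently, the $W_\alpha'$ glue to a small proper modification $\pi\colon\Y'\to\Y$. It extends by the identity over a compactification of $C$, where it gives a compact Moishezon space. By Artin's theorem \cite[Theorem~7.3]{Ar}, $\Y'$ is an algebraic space and $\pi$ is algebraic.

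Since $\pi$ is small, $K_{\Y'}$ is trivial, the central fiber is reduced with $\Q$-Cartier components, all discrepancies are unchanged, and $\sigma$ remains compatible. The set $\Sigma'$ of $\Y'$ is contained in $\pi^{-1}(\Sigma)$, so it contains no log canonical center. Thus $\Y'$ is a minimal model.

Finally, let $y=\pi(y')$. The inclusion $F_{y'}\subset F_y$ sends toric classes to toric classes, because $e_i$ either remains one of the distinguished forms at $y'$ or becomes exact. It sends $c_1(L_\alpha)$ to zero, because a power of the transform of $L_\alpha$ is trivial near $y'$. On $F_y$ the class $\gamma$ is the sum of a toric class and a multiple of $c_1(L_\alpha)$. Hence it is toric on $F_{y'}$.
\end{proof}

Since $T$ is unipotent, $H^2(X_t)$ has a basis $\gamma_1,\dots,\gamma_b$ such that $(T-1)\gamma_j$ is a combination of $\gamma_1,\dots,\gamma_{j-1}$. Applying Lemma~\ref{lem:small} to $\gamma_1,\dots,\gamma_b$ in turn, we obtain a chain of small modifications
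\[
\Y^b\to\dots\to\Y^1\to\Y^0
\]
such that every class in $H^2(X_t)$ is toric on $\Y^b$. By Theorem~\ref{thm:local}, $(\Y^b,\sigma)$ has a Kulikov chart at every point of the central fiber. The last assertion of Theorem~\ref{thm:main} follows by semistable reduction. \qed

\section{Proof of Theorem~\ref{thm:sharp}}

Let $\E\to C$ be the relatively minimal smooth model of the Legendre family $v^2=u(u-1)(u-t)$, or of any finite base change of it. Its central fiber is a cycle of rational curves, and $K_\E$ is trivial near this fiber. The 2-torsion section $(u,v)=(1,0)$ meets the identity component. So the translation $\rho$ by this section acts as $-1\in\C^*$ on the smooth part of each component. Its only fixed points are the nodes, and it acts as $-1$ on the tangent space at each of them.

Let $S$ be an abelian surface and $A$ an abelian variety of dimension $2n-3$. Put
\[
\widetilde\Y=S\times A\times\E,\qquad g=(-1,\operatorname{id},\rho),\qquad \Y=\widetilde\Y/\langle g\rangle.
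\]
On a fiber over $C^*$ the involution $g$ acts freely. It preserves the sum of translation invariant symplectic forms on $S$ and on $A\times E_t$. Hence $\Y\to C$ is a degeneration of symplectic manifolds of dimension $2n$. The construction commutes with base change over $C^*$, so it is enough to show that $\Y$ has no smooth model with trivial canonical class.

The singular locus of $\Y$ is nonempty, and transversally to it $\Y$ is isomorphic to $\C^4/\{\pm1\}$. Thus $\Y$ has terminal singularities. It carries a nowhere vanishing canonical form $\nu$, and $\nu$ vanishes along every exceptional divisor over $\Y$.

Assume that $\Y'$ is a smooth model with trivial canonical class. The spaces $\Y$ and $\Y'$ have the same global canonical forms, so $\nu$ vanishes nowhere on $\Y'$. Therefore every prime divisor of $\Y'$ is also a divisor on $\Y$. The quadratic extension $\C(\Y)\subset\C(\widetilde\Y)$ is unramified along all divisors of $\Y$. By purity of the branch locus, it defines an \'etale double cover of $\Y'$. Since $\Y'$ is proper over $C$, the extension is unramified along every divisor over $\Y$.

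On the other hand, blow up the fixed locus of $g$ in $\widetilde\Y$. The involution fixes the exceptional divisor pointwise, so the extension is ramified along it. This is a contradiction. \qed

\end{document}
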